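% Claude. Autonomous unpublished manuscript
\input amstex
\documentstyle{amsppt}

\def\C{\bold{C}}
\def\P{\bold{P}}
\def\Q{\bold{Q}}
\def\Z{\bold{Z}}
\def\eps{\varepsilon}
\def\Ob{\roman{Ob}}

\document
\magnification=1200
\NoBlackBoxes
\nologo

\centerline{\bf FLOPS, AP\'ERY NUMBERS, AND A COUNTEREXAMPLE}

\centerline{\bf TO THE QUANTUM MINIMAL MODEL CONJECTURE}

\bigskip

{\bf Abstract.} Ruan conjectured that birational smooth minimal models have isomorphic quantum cohomology after analytic continuation, and Wang extended the conjecture to $K$--equivalent manifolds. We disprove both statements. Theorem 2.2.1 expresses the genus zero invariants of the extremal ray of Abuaf's flop through Ap\'ery numbers, and thereby through modular forms of level five. Theorem 3.3.1 gives, in every dimension $\ge 5$, two birational smooth minimal models whose potentials converge but cannot be identified along any path. This remains so if nonlinear coordinate changes and rescalings preserving the identity are allowed. Corollary 3.4.1 deals with Calabi--Yau fivefolds.

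\bigskip

\centerline{\bf \S 0. Introduction}

\medskip

{\bf 0.1. Quantum cohomology and flops.} Birational smooth projective varieties with nef canonical classes have equal Betti numbers, but their cup products usually differ. Ruan's Quantum Minimal Model Conjecture ([Ru], \S 3) predicts that rational curves make up for the difference. Under a suitable linear identification of the cohomology spaces, the three--point functions of one variety should be analytic continuations of those of the other. The same assertion for arbitrary $K$--equivalent manifolds is one of the Main Conjectures of C.-L.~Wang ([Wa], 4.3).

\smallskip

The prediction was confirmed for threefolds in [LR], for simple $\P^r$--flops in [LLW], and for all ordinary flops in [LLQW]. For orbifolds it is known to need a correction. Bryan and Graber [BG] impose a hard Lefschetz condition, without which the flat structures can differ, as Coates, Iritani and Tseng showed in [CIT]. A recent counterexample among non--smooth toric flops is given in [CCL]. These examples depend on the presence of singularities, and we know of no earlier one in the literature with both varieties smooth.

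\smallskip

There are also weaker forms of invariance, in which the identification of the cohomology spaces may depend on the quantum parameters. Such are the crepant transformation conjecture of [CIT], [CR], and McLean's theorem on birational Calabi--Yau manifolds [McL]. Our results do not contradict them. They show that this additional freedom is needed for smooth varieties as well.

\smallskip

We use the five--dimensional flop found by Abuaf and studied in [Se]. Let $q$ be the variable of the flopped curve class. We find that one of the three--point functions is, up to elementary terms, the generating series of the Ap\'ery numbers $1,3,19,147,\dots$\ The conjecture requires some branch of this function to be regular at $q=\infty$. But the series is a modular form of weight one for $\Gamma_1(5)$, and $q=0$, $q=\infty$ are inequivalent cusps, so no such branch exists. Ap\'ery numbers have appeared before in the quantum cohomology of $G(2,5)$, see [BCKS], and equations with two points of maximally unipotent monodromy are familiar from [Ro].

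\medskip

{\bf 0.2. Notation and notions of equivalence.} For a smooth complex projective variety $X$ put $H=H^{ev}(X,\C )$. Let $g$ be the Poincar\'e form and $e$ the unit class. Write a point of $H$ as $x=x_0e+x_{(2)}+x_{(>2)}$ according to degree. The genus zero potential is
$$
\Phi (x)=\frac16\int_Xx^3+\sum_{\beta\ne 0}\ \sum_{k\ge 0}\frac{1}{k!}\,
\langle x_{(>2)}^{\otimes k}\rangle_{\beta}\,\exp\,(x_{(2)},\beta ).
\eqno(0.1)
$$
Its third derivatives form the {\it three--point tensor} $C_x(\gamma_1,\gamma_2,\gamma_3)=g(\gamma_1\circ\gamma_2,\gamma_3)$, where $\circ$ is the quantum product at $x$. The point $x$ ranges over $M=H$ for the big quantum cohomology and over $M=H^2$ for the small one. In both cases the $\gamma_i$ range over $H$. If $C$ converges on an open subset of $M$, a {\it branch} of $C$ is the result of its analytic continuation along any path in $M$. Primes refer to a second variety $X'$.

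\smallskip

(i) We call two small, resp. big, quantum cohomologies {\it affinely equivalent} if there are a linear isomorphism $\varphi :\,H\to H'$, an affine isomorphism $\Theta :\,M\to M'$, and branches of $C$ and $C'$ such that on a nonempty open set
$$
C'_{\Theta (x)}(\varphi\gamma_1,\varphi\gamma_2,\varphi\gamma_3)=C_x(\gamma_1,\gamma_2,\gamma_3).
\eqno(0.2)
$$

(ii) We call two big quantum cohomologies {\it conformally equivalent} if there is a biholomorphic map $\Theta$ between open subsets of $H$ and $H'$ such that $\Theta_*e=e'$ and $\Theta^*C'=\rho\,C$, for some branches and some invertible function $\rho$.

\smallskip

An isomorphism in the sense of Ruan ([Ru], Definition 2.1) or Wang is the special case $\Theta =\varphi$ of (i). Ruan also proposed a weaker ``p--version'' of his conjecture, which permits nonlinear changes of coordinates and rescalings of the three--point functions. He left the class of these transformations unspecified, and (ii) is our way of making it precise. Neither notion involves the grading, the Euler field, or a chosen birational map.

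\medskip

{\bf 0.3. Plan of the paper.} In \S 1 we construct the pairs of minimal models, distinguish their cohomology algebras, and reduce the relevant part of their potentials to series in one variable.

\smallskip

In \S 2 we calculate these series on one side of the flop. The result is Theorem 2.2.1. It is obtained by applying a transformation of Whipple to a known mirror formula.

\smallskip

In \S 3 we study all branches of these series and prove the main result, Theorem 3.3.1. In each dimension $\ge 5$ it provides birational smooth minimal models of general type whose quantum cohomologies converge and are neither affinely nor conformally equivalent. For Calabi--Yau fivefolds we disprove the conjecture in the form used in [LLW] and [LLQW], where only the extremal variable is continued.

\bigskip

\centerline{\bf \S 1. Two minimal models}

\medskip

{\bf 1.1. Abuaf's flop.} Let $V$ be a four--dimensional symplectic vector space. Its Lagrangian Grassmannian is a three--dimensional quadric $Q$. Denote by $S$ the tautological bundle on $Q$, and by $L=\Cal{O}(-1)$ the one on $\P^3=\P (V)$. Our projective bundles parametrize lines. Following [Se], consider the rank two bundles
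$$
N=S\otimes\det S\ \ \text{on}\ Q,\qquad N'=(L^{\perp}/L)\otimes L^{2}\ \ \text{on}\ \P^3.
$$
Both $\P (N)$ and $\P (N')$ are the variety $F$ of isotropic flags $L\subset S$. The two tautological line bundles coincide, because $L\otimes\det S=(S/L)\otimes L^2$, and the dual of this bundle is very ample. In particular, $N^*$ and $N^{\prime *}$ are ample.

\smallskip

Put $P=\P (N\oplus\Cal{O})$ and $P'=\P (N'\oplus\Cal{O})$. They contain $Q$, resp. $\P^3$, as the zero section, with normal bundle $N$, resp. $N'$. Blowing up the zero sections we get one and the same $\P^1$--bundle over $F$. Contracting them we get the projective cone $\overline{P}$ over $F$. Thus $P$ and $P'$ are small resolutions of $\overline{P}$. On each of them, the class $\xi$ of the relative $\Cal{O}(1)$ is the pullback of the hyperplane class of $\overline{P}$.

\smallskip

Let $h,\ell ,p$ be the classes of a hyperplane section, a line, and a point in $Q$, so that $h^2=2\ell$ and $h\ell =p$. Let $h',\ell ',p'$ be the similar classes in $\P^3$. Since $c(S)=1-h+\ell$ and $c(L^{\perp}/L)=1+\ell '$, we have
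$$
c(N)=1-3h+5\ell ,\qquad c(N')=1-4h'+5\ell '.
\eqno(1.1)
$$
Hence the canonical classes of $P$ and $P'$ equal $-3\xi$.

\medskip

{\bf 1.2. Double covers.} Fix $m\ge 3$. Let $R\subset\overline{P}$ be a smooth section by a hypersurface of degree $2m$ not containing the vertex. Denote by $X=X_m$ and $X'=X'_m$ the double covers of $P$ and $P'$ branched along $R$. They are birational smooth projective fivefolds with the nef canonical class $(m-3)\,\xi$.

\smallskip

The cover $X\to P$ is \'etale over $Q$. Therefore the preimage of $Q$ consists of two disjoint copies $Z_1,Z_2$ of $Q$, each with normal bundle $N$. They contain all curves on which $\xi$ has degree zero. The same holds on $X'$ for two copies of $\P^3$.

\proclaim{\quad 1.2.1. Lemma} We have $H^1(X,\C )=0$, and $\xi ,h$ form a basis of $H^2(X,\C )$. The same is true for $X'$ and $\xi ,h'$.
\endproclaim

{\bf Proof.} The part of $H^k(X)$ invariant under the covering involution is $H^k(P)$. The anti--invariant part is $H^k_c(P\setminus R,\Cal{L})$ for a self--dual local system $\Cal{L}$ of rank one, and so it is dual to $H^{10-k}(P\setminus R,\Cal{L})$.

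Push $\Cal{L}$ forward to the affine fivefold $\overline{P}\setminus R$. The direct image has no cohomology in degrees $>5$, by Artin's vanishing theorem. The higher direct images are supported at the vertex and vanish in degrees $>6$. Hence the anti--invariant part is zero for $k\le 3$.

\medskip

{\bf 1.3. Cup products.} We shall need to tell $X$ from $X'$ without using the grading.

\proclaim{\quad 1.3.1. Proposition} The $\C$--algebras $H^{ev}(X)$ and $H^{ev}(X')$ are not isomorphic.
\endproclaim

{\bf Proof.} For a general element $\gamma$ of the maximal ideal, the degree two component of $\gamma$ satisfies the hard Lefschetz theorem. The monodromy filtration of the nilpotent operator $\gamma\,\cup$ is then the filtration by degree. Thus any isomorphism respects these filtrations and induces a graded isomorphism. The latter identifies, up to a scalar, the quintic forms on $H^2$.

\smallskip

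By (1.1), the Segre classes of $N$ and $N'$ are $1+3h+13\ell +24p$ and $1+4h'+11\ell '+24p'$. So
$$
\int_X(a\xi +bh)^5=2a^2(24a^3+65a^2b+60ab^2+20b^3),
$$
$$
\int_{X'}(a\xi +bh')^5=2a^2(24a^3+55a^2b+40ab^2+10b^3).
\eqno(1.2)
$$
Put $a=1$. The substitutions $b=u-1$ and $b=(u-4)/3$ turn the cubic factors into multiples of
$$
20u^3+5u-1,\qquad 10u^3+15u-52.
$$
Both have simple roots. An equivalence of the quintics must therefore fix the double root $a=0$, and must take the roots of one cubic to those of the other by an affine substitution. But the affine invariant $c_1^3/(c_3c_0^2)$ of the cubic $c_3u^3+c_1u+c_0$ equals $25/4$ in the first case and $675/5408$ in the second.

\medskip

{\bf 1.4. The extremal potential.} Keep in (0.1) only the classes with $(\xi ,\beta )=0$, that is, the multiples of the line. This is the restriction to a boundary divisor of the torus of Novikov variables, a device used for exceptional curves on surfaces in [BM], 3.6. We call the result the {\it extremal quantum cohomology} of $X$, resp. $X'$.

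\smallskip

The virtual dimension of $\overline{M}_{0,0}(X,\beta )$ is $2-(m-3)(\xi ,\beta )$. Hence {\it for $m\ge 6$ the extremal quantum cohomology is the whole quantum cohomology.}

\smallskip

For a nonconstant genus zero stable map $f$ to $Q$ we have $H^0(f^*N)=0$ and $H^1(f^*T_Q)=0$. So the moduli space of maps to $X$ in $n$ times the class of a line consists of two copies of $\overline{M}_{0,k}(Q,n)$. On each copy the virtual class is the top Chern class of the bundle $\Ob$ with fibres $H^1(f^*N)$. We write $\langle\dots\rangle_n$ for the correlators of one copy, with arguments in $H^*(Q)$. After removing divisors, only two of them survive for dimensional reasons. Put
$$
A(q)=\sum_{n\ge 1}\langle p\rangle_n\,q^n,\quad
B(q)=\sum_{n\ge 1}\langle\ell ,\ell\rangle_n\,q^n,\quad
D=q\frac{d}{dq},\quad \Psi =D^2A.
$$
Define linear functions on $H$ by $x|_{Z_i}=x_0+th+y_i\ell +z_ip$. By Lemma 1.2.1, $t$ does not depend on $i$. The extremal potential of $X$ is
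$$
\frac16\int_Xx^3+\sum_{i=1,2}\left(z_i\,A(q)+\frac12\,y_i^2\,B(q)\right),\qquad q=\exp t.
\eqno(1.3)
$$
The same formula holds for $X'$, with the series $A',B'$ defined by $(\P^3,N')$.

\proclaim{\quad 1.4.1. Lemma} The series $A,B,A',B'$ have positive radii of convergence.
\endproclaim

{\bf Proof.} We localize as in [Ko], using a maximal torus of $Sp(V)$. At each fixed point of $Q$ or $\P^3$ the three tangent weights are pairwise non--proportional. Give the two equivariant parameters the values $1$ and $\sqrt{-1}$. Then the ratios of these weights are not real. A correlator of degree $n$, with at most two arguments, becomes a sum over decorated trees $\Gamma$. Below $\kappa$ denotes various constants independent of $n$ and $\Gamma$.

\smallskip

Consider an edge of degree $d$ with tangent weight $w$. The numerator of its factor is a product of $O(d)$ bounded weights. Up to sign, the denominator is the product of $d\,(d!)^2(w/d)^{2d}$ and of $O(d)$ weights lying on the lines $w'+\bold{R}w$, where $w'$ is another tangent weight at an end point. These lines miss zero. Hence the edge factor is bounded by $\kappa^d$.

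\smallskip

Consider a vertex with $k\le 2$ marked points and $v$ edges, of degrees $d_j$ and weights $w_j$. Put $d=\sum d_j$. Up to a factor bounded by $\kappa^v$, it contributes
$$
\prod_j(d_j/w_j)\cdot\Bigl(\sum_jd_j/w_j\Bigr)^{v+k-3}.
$$
If the exponent is negative, then $v\le 2$ and the sum is bounded away from zero. In all cases the contribution is at most $\kappa^d(v-1)!$ in absolute value, because $d^{v-1}\le (v-1)!\,\exp d$.

\smallskip

Thus $\Gamma$ contributes at most $\kappa^n\prod (v-1)!/|\roman{Aut}\,\Gamma |$, the product being taken over the vertices. The sum of the numbers $\prod (v-1)!/|\roman{Aut}\,\Gamma |$ does not exceed the number of decorated plane trees of total degree $n$, which is at most $\kappa^n$.

\bigskip

\centerline{\bf \S 2. Ap\'ery numbers as Gromov--Witten invariants}

\medskip

{\bf 2.1. Ap\'ery's equation.} Consider the polynomials
$$
w_j(\nu )=\binom{\nu}{j}^2\binom{\nu +j}{j},\qquad j\ge 0.
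$$
We evaluate them at $\nu =n+\eps$ in the ring $\Q [\eps ]/(\eps^2)$, where $n\ge 0$ is an integer. There $w_j(\nu )=0$ for $j>n$, so that $b(\nu )=\sum_jw_j(\nu )$ is a finite sum. Define two series by
$$
\sum_{n\ge 0}b(n+\eps )\,s^n=\varpi (s)+\eps\,\varpi_1(s).
\eqno(2.1)
$$
The coefficients of $\varpi =1+3s+19s^2+147s^3+\dots$ are the Ap\'ery numbers attached to $\zeta (2)$, and $\varpi_1=5s+\dots$

\smallskip

Put $W_j=(j^2+(6\nu +3)j-11\nu^2-9\nu -2)\,w_j(\nu )$ and $W_{-1}=0$. The classical identity (see [vdP])
$$
(\nu +1)^2w_j(\nu +1)-(11\nu^2+11\nu +3)\,w_j(\nu )-\nu^2w_j(\nu -1)=W_j-W_{j-1}
$$
is polynomial in $\nu$, so we may sum it over $j$ at $\nu =n+\eps$. For $n=0$ the last term on the left vanishes. The resulting recursion says that $\varpi$ and $\varpi\log s+\varpi_1$ are annihilated by
$$
\theta^2-s\,(11\theta^2+11\theta +3)-s^2(\theta +1)^2,\qquad \theta =s\frac{d}{ds}.
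\eqno(2.2)
$$

\medskip

{\bf 2.2. The extremal functions.} The following formulas determine (1.3) completely.

\proclaim{\quad 2.2.1. Theorem} We have
$$
2+5\,\Psi (q)=(2+q)\,\varpi (-q),\qquad 5\,B(q)=\frac{\varpi_1(-q)}{\varpi (-q)}.
\eqno(2.3)
$$
\endproclaim

The proof occupies 2.3--2.5.

\medskip

{\bf 2.3. The mirror formula.} The total space of $N$ is the GIT quotient by $GL_2$ of the affine hypersurface
$$
\{\,(v_1,v_2,\zeta )\in\roman{Hom}\,(\C^2,V)\oplus (\C^2\otimes\det )\ |\ v_1\perp v_2\,\}.
$$
The semistable locus is given by the linear independence of $v_1,v_2$. For the diagonal torus it is given by $v_1\ne 0,\,v_2\ne 0$. Both loci are smooth, both actions are free, and the anticanonical character is trivial. A maximal torus of $Sp(V)$, together with the dilations of the fibres, acts on the quotient with isolated fixed points.

\smallskip

We use two published results about such quotients. The first is the abelian/nonabelian correspondence, proposed in [BCK] and proved for equivariant quasimap $I$--functions in [We]. Let $\sigma_1,\sigma_2$ be the Chern roots of $S^*$, so that $h=\sigma_1+\sigma_2$. Let $\alpha$ run over the four weights of $V$, and let $\lambda$ be the weight of the dilations. Then the small $I$--function is $1+\sum_{n\ge 1}q^nI_n$, where
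$$
I_n=(-1)^n\prod_{j=1}^n(h+j\hbar )\sum_{k_1+k_2=n}
\frac{\sigma_1-\sigma_2+(k_1-k_2)\hbar}{\sigma_1-\sigma_2}\
\prod_{i=1}^2\frac{\prod_{j=0}^{n+k_i-1}(\lambda -h-\sigma_i-j\hbar )}
{\prod_{\alpha}\prod_{j=1}^{k_i}(\sigma_i+\alpha +j\hbar )}.
\eqno(2.4)
$$
The second is the mirror theorem for semipositive quotients with isolated torus fixed points ([CK], 5.5). It implies that an $I$--function of the form $1+O(\hbar^{-2})$ equals the $J$--function. In our case the conclusion reads
$$
I_n=c_2(N)\cdot\roman{ev}_*\,\frac{c_{top}(\Ob )}{\hbar\,(\hbar -\psi )},
\eqno(2.5)
$$
where $\roman{ev}:\,\overline{M}_{0,1}(Q,n)\to Q$ and all classes are equivariant.

\smallskip

Let us check the assumption on $I$. The two factors with $j=0$ in (2.4) form $c_2(N)$. What remains is homogeneous of degree $-2$. By symmetry it has no pole along $\sigma_1=\sigma_2$, so its expansion in $\hbar^{-1}$ has polynomial coefficients. Hence this expansion starts with $\hbar^{-2}$.

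\smallskip

Now cancel $c_2(N)$ in (2.5), and put $\lambda =0$, $\hbar =1$. Since $H^2_{Sp(V)}(Q)$ is spanned by $h$, the right hand side becomes
$$
\langle p\rangle_n+\langle\psi\ell\rangle_n\,h+\text{terms of higher degree}.
$$
Restrict this to a fixed point. There the weights $\alpha$ are $\pm\sigma_1,\pm\sigma_2$. Finally, put $\sigma_1=\eps$ and $\sigma_2=0$, where for the moment $\eps$ is a free variable. With the notation $(a)_k=a(a+1)\dots (a+k-1)$, we obtain from (2.4) the rational function
$$
K_n=\sum_{k=0}^n\frac{\eps +2k-n}{\eps}\cdot
\frac{(1+\eps )_n\,(1+2\eps )_{n+k-1}\,(1+\eps )_{2n-k-1}}
{k!\,(1+2\eps )_k\,(1+\eps )_k^2\,(n-k)!^2\,(1+\eps )_{n-k}\,(1-\eps )_{n-k}},
\eqno(2.6)
$$
and we have shown that
$$
K_n\equiv\langle p\rangle_n+\eps\,\langle\psi\ell\rangle_n\quad\roman{mod}\ \eps^2.
\eqno(2.7)
$$

\medskip

{\bf 2.4. Summation.} The sum (2.6) is very well poised. The passage from such sums to binomial sums of Ap\'ery type is a known technique, see [KR].

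\proclaim{\quad 2.4.1. Lemma} For $n\ge 1$ and $\nu =n+\eps$ we have
$$
5\,\nu^2K_n\equiv (-1)^n\,(2\,b(\nu )-b(\nu -1))\quad\roman{mod}\ \eps^2.
$$
\endproclaim

{\bf Proof.} We use the following limiting case of Whipple's transformation ([Ba], 4.3--4.4):
$$
\sum_{k=0}^n(-1)^k\,\frac{a+2k}{a}\,
\frac{(a)_k(b)_k(c)_k(d)_k(-n)_k}{k!\,(1+a-b)_k(1+a-c)_k(1+a-d)_k(1+a+n)_k}=
$$
$$
\frac{(1+a)_n}{(1+a-d)_n}\,\sum_{k=0}^n\frac{(1+a-b-c)_k(d)_k(-n)_k}{k!\,(1+a-b)_k(1+a-c)_k}.
\eqno(2.8)
$$
Take $a=\eps -n$, $b=n+2\eps$, $c=-n-\eps$, $d=-n$. The rule $(u)_{r-k}=(-1)^k(u)_r/(1-u-r)_k$ shows that (2.6) is the left hand side of (2.8) multiplied by
$$
\frac{a}{\eps}\cdot\frac{(1+2\eps )_{n-1}(1+\eps )_{2n-1}}{n!^2\,(1-\eps )_n}.
$$
We have $a\,(1+a)_n=(-1)^n\,\eps\,(1-\eps )_n$ and $1+a-b-c=1-n$. Putting $j=n-k$ on the right of (2.8), we get
$$
K_n=(-1)^n\,\frac{(n-1)!\,(1+2\eps )_{n-1}}{(1+\eps )_n}\,
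\sum_{j=1}^n\frac{(1+\eps )_{n+j-1}}{(j-1)!\,j!^2\,(n-j)!\,(1+2\eps )_{n-j}}.
$$
Since $r!\,(1+2\eps )_r\equiv (1+\eps )_r^2$ modulo $\eps^2$, it follows that
$$
\nu^2K_n\equiv (-1)^n\sum_{j=0}^n\frac{j}{\nu +j}\,w_j(\nu ).
\eqno(2.9)
$$
Now put $v_j=j^3w_j(\nu )/(\nu +j)$. Then $v_{j+1}=(\nu -j)^2w_j(\nu )$, and
$$
2\,w_j(\nu )-w_j(\nu -1)-\frac{5j}{\nu +j}\,w_j(\nu )=
\frac{\nu^2-\nu j-j^2}{\nu\,(\nu +j)}\,w_j(\nu )=\frac{v_{j+1}-v_j}{\nu^2}.
$$
Sum this over $0\le j\le n$. As $v_0=0$ and $v_{n+1}\equiv 0$, the lemma follows from (2.9).

\medskip

{\bf 2.5. Proof of Theorem 2.2.1.} We calculate with the extremal correlators of $P$, which contains a single copy of $Q$. There $h\circ h=h^2+\Psi\,[Q]$. By (1.1), this class restricts to $(2+5\Psi )\,\ell$ on $Q$. The topological recursion relation therefore gives
$$
\sum_{n\ge 1}\langle\psi\ell ,h,h\rangle_n\,q^n=(2+5\Psi )\,B.
$$
By the divisor axiom, $\langle\psi\ell ,h,h\rangle_n=n^2\langle\psi\ell\rangle_n+2n\,\langle p\rangle_n$. Together with (2.7) this yields
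$$
\sum_{n\ge 1}(n+\eps )^2K_n\,q^n\equiv\Psi +\eps\,(2+5\Psi )\,B.
$$
On the other hand, by Lemma 2.4.1 and (2.1), five times the left hand side is congruent to
$$
(2+q)\,\bigl(\varpi (-q)+\eps\,\varpi_1(-q)\bigr)-2.
$$
Comparing the coefficients of $1$ and $\eps$, we obtain (2.3).

\medskip

{\bf 2.6. First values.} Formulas (2.3) give:

\medskip

\settabs 5\columns
\+ $n$ & $1$ & $2$ & $3$ & $4$ \cr
\+ $n^2\langle p\rangle_n$ & $-1$ & $7$ & $-55$ & $471$ \cr
\+ $n\,\langle\ell ,\ell\rangle_n$ & $-1$ & $9$ & $-88$ & $893$ \cr

\medskip

The values for $n=1$ can be checked directly. Lines in $Q$ are the curves $\P (L^{\perp}/L)$, so they are parametrized by $\P^3$. On such a line $N$ is an extension of $L\otimes (S/L)^2$ by $L^2\otimes S/L$, whence $\Ob =L$. Passing through a point, or meeting two general lines, cuts out a line in $\P^3$. Thus both invariants equal $-1$.

\bigskip

\centerline{\bf \S 3. Analytic continuation}

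\medskip

{\bf 3.1. Modular uniformization.} We recall the following facts from [Be] (see also [Za]). The group $\Gamma_1(5)$ acts freely on the upper half plane $\Cal{H}$. The function
$$
s(\tau )=e^{2\pi i\tau}\prod_{n\ge 1}(1-e^{2\pi in\tau})^{5\left(\frac{n}{5}\right)}
$$
identifies the quotient with the complement in $\P^1$ of $0$, $\infty$ and the two roots of $s^2+11s-1$. The series $E(\tau )=\varpi (s(\tau ))$ extends to a modular form of weight one for $\Gamma_1(5)$.

\smallskip

By modularity, $\tau E$ is a linear combination of branches of $\varpi$, and so it solves (2.2). Comparing expansions at $s=0$ we get $2\pi i\tau =\log s+\varpi_1/\varpi$. Thus Theorem 2.2.1 takes the form
$$
q=-s(\tau ),\qquad 2+5\,\Psi =(2+q)\,E(\tau ),\qquad 1+5\,DB=2\pi i\,D\tau .
\eqno(3.1)
$$
Let $q_{\pm}$ be the roots of $q^2-11q-1$, and put $\Sigma =\{0,\infty ,q_+,q_-\}$. Formulas (3.1) continue $\Psi$ and $DB$ along every path in $\P^1\setminus\Sigma$.

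\proclaim{\quad 3.1.1. Lemma} Let $\Delta^*$ be a small punctured disc around a point of $\Sigma$. Continue $\Psi$ along a path in $\P^1\setminus\Sigma$ ending in $\Delta^*$, and then along all paths in $\Delta^*$. Assume that the values so obtained over each point of $\Delta^*$ form a bounded set. Then the centre of $\Delta^*$ is $0$, and the resulting branches of $\Psi$ and $DB$ are the original power series.
\endproclaim

{\bf Proof.} The lift of the path to $\Cal{H}$ ends in a component of the preimage of $\Delta^*$. This component is a neighbourhood of a cusp, and its stabilizer is generated by a parabolic element $T\in\Gamma_1(5)$.

Suppose that the cusp is not $i\infty$. Then the lower left entry $c$ of $T$ is nonzero, and that of $T^k$ equals $\pm kc$. Therefore
$$
|E(T^k\tau )|\ge |kc|\cdot\roman{Im}\,\tau\cdot |E(\tau )|.
$$
For a general $\tau$ this contradicts the assumption, in view of (3.1). So the cusp is $i\infty$. It lies over $q=0$, and near it (3.1) gives the original series.

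\medskip

In particular, $\Psi$ cannot be continued holomorphically along any path that reaches $q_+$ or $q_-$. Indeed, the lemma would fail at the first such point of the path.

\medskip

{\bf 3.2. Comparison of the two models.} Let $C$ and $C'$ now be the extremal three--point tensors of $X$ and $X'$. We shall use only the following four properties.

\smallskip

(a) The tensors $C$ and $C'$ are polynomial in the linear coordinates other than $t$, resp. $t'$. Their coefficients are convergent power series in $\exp t$, resp. $\exp t'$, whose constant terms give the cup product. For $C$ these coefficients are linear combinations of $1$ and of the series $D^k\Psi$, $D^{k+1}B$ with $k\ge 0$.

\smallskip

(b) One of the components of $C$ equals $4\,\Psi (\exp t)$.

\smallskip

(c) For both varieties and all branches, $H^{\ge j}\circ H^{\ge k}\subset H^{\ge j+k}$.

\smallskip

(d) The algebras $(H,\cup )$ and $(H',\cup )$ are not isomorphic.

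\smallskip

Property (a) follows from (1.3) and Lemma 1.4.1. The component in (b) is $C(h,h,h^3)$. Property (c) follows from the dimension axiom, since $c_1$ vanishes on all contributing classes; the vanishing of a component survives analytic continuation. Finally, (d) is Proposition 1.3.1.

\proclaim{\quad 3.2.1. Theorem} Let $m\ge 3$. The extremal quantum cohomologies of $X_m$ and $X'_m$, small or big, are not affinely equivalent. The big ones are not conformally equivalent either.
\endproclaim

{\bf Proof.} Assume first that (0.2) holds for some $\varphi$ and $\Theta$.

\smallskip

{\it Step 1.} Continue $C'$ backwards along the path defining its branch. Identity (0.2) provides a simultaneous continuation of $C$. We may therefore suppose that $C'$ is the original series on a half space
$$
U'=\{\,x'\in M'\ |\ \roman{Re}\,t'(x')<-\kappa\,\},
$$
with $\kappa$ as large as we wish. Then a branch $\widetilde{C}$ of $C$ is holomorphic on the half space $U=\Theta^{-1}(U')$ and satisfies (0.2) there.

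\smallskip

{\it Step 2.} The component (b) of $\widetilde{C}$ depends only on $t$. It defines a holomorphic branch $\widetilde{\Psi}$ of $\Psi (\exp t)$ on the set $t(U)$, which is either $\C$ or a half plane. By the remark after Lemma 3.1.1, $t(U)$ contains no point of $\log q_++2\pi i\,\Z$. Hence it is a half plane with vertical boundary. It follows that
$$
t(x)=\mu\,t'(\Theta x)+\delta ,\qquad \mu\in\bold{R}\setminus\{0\},\ \delta\in\C .
$$

{\it Step 3.} Put $x(u)=\Theta^{-1}(uh')$ for $\roman{Re}\,u<-\kappa$, so that $t(x(u))=\mu u+\delta$. The tensor $C'_{uh'}$ has period $2\pi i$ in $u$. By (0.2), $\widetilde{\Psi}$ is then bounded on every vertical line in $t(U)$. The exponential maps $t(U)$ onto a small punctured disc around $0$ or $\infty$, and Lemma 3.1.1 applies. It shows that $\mu >0$ and, in view of (a), that $\widetilde{C}$ is the original series.

\smallskip

{\it Step 4.} Let $u\to -\infty$ along the real axis. The coordinates of $x(u)$ grow at most linearly, while $q$ decays exponentially. So both sides of (0.2) tend to their classical parts, and
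$$
\int_{X'}\varphi\gamma_1\cup\varphi\gamma_2\cup\varphi\gamma_3=\int_X\gamma_1\cup\gamma_2\cup\gamma_3 .
$$
This trilinear form determines the algebra. In fact, the operators $G$ satisfying $\int (G\gamma_1)\gamma_2\gamma_3=\int\gamma_1(G\gamma_2)\gamma_3$ are exactly the multiplications, as one sees by putting $\gamma_2=e$. We have reached a contradiction with (d).

\smallskip

Assume now that $\Theta$ is a conformal equivalence. Since $g=C(e,\cdot ,\cdot )$, we have $\Theta^*g'=\rho\,g$, and so $\Theta$ respects the quantum products. By (c) every tangent algebra is local, and its only character is $dx_0$. Hence $\Theta^*dx'_0=dx_0$. Thus $dx_0$ is parallel for both $g$ and $\rho\,g$.

\smallskip

Write locally $\rho =\exp 2f$. The two Levi--Civita connections differ by the tensor
$$
df(v)\,w+df(w)\,v-g(v,w)\,\roman{grad}\,f .
$$
Applying $dx_0$ to it we find
$$
df\otimes dx_0+dx_0\otimes df=dx_0(\roman{grad}\,f)\cdot g.
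$$
The left hand side has rank at most two, whereas $\dim H>2$. So both sides vanish, and $df=0$. Therefore $\rho$ is constant and $\Theta$ is affine. Then (0.2) holds with $\varphi =\rho^{-1/3}\,d\Theta$, which we have already excluded.

\medskip

{\bf 3.3. Minimal models of general type.} We can now prove the main result.

\proclaim{\quad 3.3.1. Theorem} In every dimension $\ge 5$ there are two birational smooth projective varieties with nef and big canonical classes which have the following properties.

\smallskip

a) Their genus zero potentials converge on half spaces.

\smallskip

b) Their quantum cohomologies, small or big, are not affinely equivalent.

\smallskip

c) Their big quantum cohomologies are not conformally equivalent.

\smallskip

In particular, the Quantum Minimal Model Conjecture and its extension to $K$--equivalent manifolds are false.
\endproclaim

{\bf Proof.} In dimension five take $X=X_6$ and $X'=X'_6$. By 1.4 their quantum cohomologies coincide with the extremal ones, and it remains to apply Lemma 1.4.1 and Theorem 3.2.1.

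\smallskip

In dimension $5+r$ with $r\ge 1$, take $X\times Y$ and $X'\times Y$, where $Y\subset\P^{r+1}$ is a smooth hypersurface of degree $2r+5$. It suffices to verify (a)--(d) of 3.2 for their full three--point tensors.

\smallskip

If a curve class has nonzero projection to $Y$, its canonical degree is at least $r+3$. The space of unpointed maps then has negative virtual dimension, and the class does not contribute. For the remaining classes, the moduli space and its virtual class are those of $X$ multiplied by $Y$. So the quantum part of the potential is
$$
\sum_{i=1,2}\int_Y\left(z_i\,A(\exp (t+\eta ))+\frac12\,y_i^2\,B(\exp (t+\eta ))\right).
$$
Here $t+\eta ,\,y_i,\,z_i\in H^{ev}(Y)$ are the coefficients of $h,\ell ,p$ in the restriction of $x$ to $Z_i\times Y$, with $t\in\C$ and $\eta$ nilpotent. The same formula holds for $X'\times Y$. This gives (a). It also gives (b), the required component being $C(h,h,h^3\otimes [pt])$. Property (c) holds for the same reason as before.

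\smallskip

For (d) we argue as in 1.3.1. By Lemma 1.2.1, $H^2(X\times Y)=H^2(X)\oplus H^2(Y)$. The top intersection form on this space is a multiple of the product of the quintic (1.2) and the top form of $Y$. The latter is a power of a linear form if $r\ne 2$, and an irreducible quadric if $r=2$. Among the linear factors of the product, the four distinct factors of the quintic span the only plane containing three pairwise non--proportional ones. Hence an isomorphism of the algebras would identify the two quintics, and this is impossible.

\medskip

{\bf 3.4. Calabi--Yau fivefolds.} For $m=3$ the canonical bundles of $X$ and $X'$ are trivial. Moreover, $H^i(\Cal{O}_X)=H^i(\Cal{O}_P)\oplus H^i(K_P)$ vanishes for $0<i<5$, and similarly for $X'$. Now curve classes with $(\xi ,\beta )>0$ can contribute as well.

\smallskip

In this situation we understand the conjecture as in [LLW] and [LLQW]. The three--point functions are formal series graded by $(\xi ,\beta )$, and each term is continued analytically in the extremal variable $q$. The linear isomorphism is required to match the lines spanned by the two extremal classes.

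\proclaim{\quad 3.4.1. Corollary} The quantum cohomologies, small or big, of the birational Calabi--Yau fivefolds $X_3$ and $X'_3$ are not isomorphic in this sense.
\endproclaim

{\bf Proof.} The terms with $(\xi ,\beta )=0$ would provide an affine equivalence of the extremal quantum cohomologies, contrary to Theorem 3.2.1.

\medskip

{\bf 3.4.2. Question.} The conjecture holds for threefolds by [LR], and fails from dimension five on. {\it Does it hold for all pairs of birational smooth minimal fourfolds?}

\bigskip

\centerline{\bf References}

\medskip

[Ba] W.~N.~Bailey. {\it Generalized hypergeometric series.} Cambridge Tracts in Math. and Math. Phys., 32, Cambridge Univ. Press, 1935.

\smallskip

[BCKS] V.~Batyrev, I.~Ciocan-Fontanine, B.~Kim, D.~van Straten. {\it Conifold transitions and mirror symmetry for Calabi--Yau complete intersections in Grassmannians.} Nucl. Phys. B, 514 (1998), 640--666.

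\smallskip

[BM] A.~Bayer, Yu.~Manin. {\it (Semi)simple exercises in quantum cohomology.} In: The Fano Conference, Univ. Torino, 2004, 143--173.

\smallskip

[BCK] A.~Bertram, I.~Ciocan-Fontanine, B.~Kim. {\it Gromov--Witten invariants for abelian and nonabelian quotients.} J. Algebraic Geom., 17 (2008), 275--294.

\smallskip

[Be] F.~Beukers. {\it Irrationality proofs using modular forms.} Ast\'erisque, 147--148 (1987), 271--283.

\smallskip

[BG] J.~Bryan, T.~Graber. {\it The crepant resolution conjecture.} Proc. Sympos. Pure Math., 80, Part 1 (2009), 23--42.

\smallskip

[CCL] T.-C.~Chen, J.-H.~Chong, H.-W.~Lin. {\it Quantum invariance under non--smooth toric flops of the simplest type.} Preprint arXiv:2608.24066.

\smallskip

[CK] I.~Ciocan-Fontanine, B.~Kim. {\it Wall--crossing in genus zero quasimap theory and mirror maps.} Algebraic Geometry, 1 (2014), 400--448.

\smallskip

[CIT] T.~Coates, H.~Iritani, H.-H.~Tseng. {\it Wall--crossings in toric Gromov--Witten theory I: crepant examples.} Geom. Topol., 13 (2009), 2675--2744.

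\smallskip

[CR] T.~Coates, Y.~Ruan. {\it Quantum cohomology and crepant resolutions: a conjecture.} Ann. Inst. Fourier, 63 (2013), 431--478.

\smallskip

[Ko] M.~Kontsevich. {\it Enumeration of rational curves via torus actions.} Progr. Math., 129 (1995), 335--368.

\smallskip

[KR] C.~Krattenthaler, T.~Rivoal. {\it Hyperg\'eom\'etrie et fonction z\^eta de Riemann.} Mem. Amer. Math. Soc., 186 (2007), no. 875.

\smallskip

[LLQW] Y.-P.~Lee, H.-W.~Lin, F.~Qu, C.-L.~Wang. {\it Invariance of quantum rings under ordinary flops III: a quantum splitting principle.} Cambridge J. Math., 4 (2016), 333--401.

\smallskip

[LLW] Y.-P.~Lee, H.-W.~Lin, C.-L.~Wang. {\it Flops, motives, and invariance of quantum rings.} Ann. of Math., 172 (2010), 243--290.

\smallskip

[LR] A.-M.~Li, Y.~Ruan. {\it Symplectic surgery and Gromov--Witten invariants of Calabi--Yau 3--folds.} Invent. Math., 145 (2001), 151--218.

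\smallskip

[McL] M.~McLean. {\it Birational Calabi--Yau manifolds have the same small quantum products.} Ann. of Math., 191 (2020), 439--579.

\smallskip

[vdP] A.~van der Poorten. {\it A proof that Euler missed.} Math. Intelligencer, 1 (1979), 195--203.

\smallskip

[Ro] E.~R\o dland. {\it The Pfaffian Calabi--Yau, its mirror, and their link to the Grassmannian $G(2,7)$.} Compositio Math., 122 (2000), 135--149.

\smallskip

[Ru] Y.~Ruan. {\it Surgery, quantum cohomology and birational geometry.} Amer. Math. Soc. Transl. (2), 196 (1999), 183--198. Preprint math/9810039.

\smallskip

[Se] E.~Segal. {\it A new 5--fold flop and derived equivalence.} Bull. London Math. Soc., 48 (2016), 533--538.

\smallskip

[Wa] C.-L.~Wang. {\it $K$--equivalence in birational geometry.} In: Second International Congress of Chinese Mathematicians. Preprint math/0204160.

\smallskip

[We] R.~Webb. {\it The abelian--nonabelian correspondence for $I$--functions.} Int. Math. Res. Not., 2023. Preprint arXiv:1804.07786.

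\smallskip

[Za] D.~Zagier. {\it Integral solutions of Ap\'ery--like recurrence equations.} CRM Proc. Lecture Notes, 47 (2009), 349--366.

\enddocument
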